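\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The maximal Hilbert transform with two weights]
{Testing conditions and the two-weight boundedness of the maximal Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
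For every $1<p<\infty$ we characterize the pairs of locally finite measures $(\sigma,u)$, without common point masses, for which the non-centered maximal Hilbert transform maps $L^p(\sigma)$ into $L^p(u)$. It is necessary and sufficient that the maximal operator satisfy a testing condition on intervals and that the linear operator satisfy a dual testing condition on subsets of intervals. Lacey, Sawyer and Uriarte-Tuero had given a characterization when $\sigma$ is doubling; we assume no doubling, energy or bump condition. When $p=2$ we obtain a characterization by the Poisson $A_2$ condition and testing on intervals alone. We also construct weights for which the Hilbert transform is bounded and the Hardy--Littlewood maximal operator is bounded in both directions, but the maximal Hilbert transform is unbounded. Thus the norm form of Cotlar's inequality fails for two weights.
\end{abstract}

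\maketitle

\section{Introduction}

The subject of this paper is the two-weight norm inequality for the maximal truncations of the Hilbert transform. We begin with the definitions needed to state the problem. For a finite, compactly supported signed measure $\nu$ on $\R$, let
\[
H_\eps\nu(x)=\int_{|x-y|>\eps}\frac{d\nu(y)}{x-y},\qquad
H_\sharp\nu=\sup_{\eps>0}|H_\eps\nu|,\qquad
M\nu(x)=\sup_{I\ni x}\frac{|\nu|(I)}{|I|}.
\]
As in \cite{LSU1}, we also allow truncations that are off center by a bounded factor:
\[
H_\natural\nu(x)=\sup_{\substack{a,b>0\\ 1/2\le a/b\le2}}
\bigg|\int_{\R\setminus[x-a,x+b]}\frac{d\nu(y)}{x-y}\bigg|.
\]
Clearly $H_\sharp\nu\le H_\natural\nu\le H_\sharp\nu+CM\nu$. If $\nu\geq0$, then comparing $(a,b)=(r,r)$ with $(a,b)=(r,2r)$ gives $\nu((x+r,x+2r])\le4rH_\natural\nu(x)$, and similarly on the left of $x$. Hence
\begin{equation}\label{eq:M-by-H}
M\nu(x)\le CH_\natural\nu(x)\qquad\text{if $\nu\ge0$ and $\nu(\{x\})=0$.}
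\end{equation}

Throughout, $1<p<\infty$, and $\sigma$ and $u$ are non-zero, locally finite, positive Borel measures on $\R$ with no common point mass. In particular, they may be any two weights. The problem is to decide when
\begin{equation}\label{eq:main}
\|H_\natural(f\sigma)\|_{L^p(u)}\le\fN\,\|f\|_{L^p(\sigma)}
\end{equation}
for all compactly supported $f$; we write $\fN$ for the best constant. By the inequalities above, \eqref{eq:main} holds if and only if the same estimate holds for both $H_\sharp$ and $M$. For weights with $\sigma=v^{1-p'}$, it says that $H_\natural:L^p(v)\to L^p(u)$.

Muckenhoupt and Wheeden conjectured that a singular integral is bounded whenever
\begin{equation}\label{eq:MW}
M(\cdot\,\sigma):L^p(\sigma)\to L^p(u),\qquad M(\cdot\,u):L^{p'}(u)\to L^{p'}(\sigma).
\end{equation}
Reguera and Scurry \cite{RS}, building on work of Reguera and Thiele \cite{RT}, showed that this is false, and Cruz-Uribe, Reznikov and Volberg \cite{CRV} disproved the weak-type version. One response has been to strengthen the hypotheses. This leads to bump conditions: see \cite{CRV} for separated logarithmic bumps, Lerner \cite{Le1} for joint bumps, and Zhou \cite{Zh} for separated Orlicz bumps in $L^2$. In a related direction, Lerner and Ombrosi \cite{LO} recently proved that $M$ controls the Hilbert transform in $L^p(u)$ exactly when $u\in C_p$. Such conditions are not necessary for a two-weight inequality.

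Necessary and sufficient conditions are expected to be testing conditions, as in Sawyer's theorems for positive operators \cite{S1,S2}. For $p=2$, Nazarov, Treil and Volberg showed that \eqref{eq:MW} and testing on intervals imply that the Hilbert transform is bounded (see \cite{Vo} and \cite[Section~6]{CRV}). The definitive result for the linear operator in $L^2$ is due to Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{La1}; Hyt\"onen \cite{Hy} extended it to measures with common point masses. Let
\[
\mathcal A_2=\sup_IP(\sigma,I)P(u,I),\qquad
P(\sigma,I)=\int_\R\frac{|I|\,d\sigma(x)}{(|I|+\dist(x,I))^2}.
\]

\begin{theorem}[\cite{LSSU,La1}]\label{thm:LSSU}
The operators $H_\eps(\cdot\,\sigma):L^2(\sigma)\to L^2(u)$ are uniformly bounded if and only if $\mathcal A_2<\infty$ and, uniformly in $\eps$ and in the interval $I$,
\[
\int_I|H_\eps(\chi_I\sigma)|^2\,du\le C\sigma(I),\qquad
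\int_I|H_\eps(\chi_Iu)|^2\,d\sigma\le Cu(I).
\]
\end{theorem}

For $p\ne2$ the direct analogue of this theorem is false \cite{ALSU}; see \cite{SW} for positive results with quadratic testing conditions. A related $L^2$ theorem, for the Cauchy integral and a fixed measure in the half-plane, is proved in \cite{LSSUW}.

The closest earlier work on \eqref{eq:main} is by Lacey, Sawyer and Uriarte-Tuero \cite{LSU1}, who used smooth cut-offs. They characterized the weak-type inequality in general, and the strong-type inequality \emph{when $\sigma$ is doubling}. Their strong-type conditions are an $A_p$ condition with tails, a testing condition for $H_\natural$ on all subsets of an interval, a dual condition in which $H_\natural$ is applied to every $L^p(\sigma)$ function on an interval, and, for $p>2$, an additional Poisson condition. For dyadic shifts there is a two-weight theorem for maximal truncations in \cite{HLM}, which involves a further non-standard testing condition. As far as we know, the doubling hypothesis in \cite{LSU1} has not been removed for any $p$.

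\medskip

Our main result removes that hypothesis for all $p$, and with simpler conditions. Let $\fT$ and $\fT^*$ be the best constants in
\begin{gather}
\int_IH_\natural(\chi_I\sigma)^p\,du\le\fT^p\,\sigma(I),\label{eq:test}\\
\int_I|H_\eps(\chi_Eu)|^{p'}\,d\sigma\le(\fT^*)^{p'}\,u(I),\label{eq:test-dual}
\end{gather}
where $I$ is any bounded interval, $E$ is any Borel subset of $I$, and $\eps>0$.

\begin{theorem}\label{thm:main}
Given $p$, $1<p<\infty$, inequality \eqref{eq:main} holds if and only if \eqref{eq:test} and \eqref{eq:test-dual} hold. Moreover,
\[
\max(\fT,\fT^*)\le\fN\le C_p(\fT+\fT^*).
\]
\end{theorem}

\begin{remark}
No $A_p$ condition has to be assumed. Condition \eqref{eq:test-dual} involves only the linear operator, and by duality it follows from the uniform weak-type inequality for the $H_\eps$. So \emph{$H_\natural$ is of strong type if and only if the Hilbert transform is of weak type and $H_\natural$ satisfies \eqref{eq:test}}.
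\end{remark}

There are two cases in which only intervals need to be tested.

\begin{corollary}\label{cor:L2}
For $p=2$, inequality \eqref{eq:main} holds if and only if $\mathcal A_2<\infty$ and, uniformly in $\eps$ and $I$,
\[
\int_IH_\natural(\chi_I\sigma)^2\,du\le C\sigma(I),\qquad
\int_I|H_\eps(\chi_Iu)|^2\,d\sigma\le Cu(I).
\]
\end{corollary}

\begin{corollary}\label{cor:two-sided}
Given $p$, $1<p<\infty$, the operators $H_\natural(\cdot\,\sigma):L^p(\sigma)\to L^p(u)$ and $H_\natural(\cdot\,u):L^{p'}(u)\to L^{p'}(\sigma)$ are both bounded if and only if, uniformly in $I$,
\[
\int_IH_\natural(\chi_I\sigma)^p\,du\le C\sigma(I),\qquad
\int_IH_\natural(\chi_Iu)^{p'}\,d\sigma\le Cu(I).
\]
\end{corollary}

Cotlar's inequality suggests that \eqref{eq:main} should follow from the boundedness of the Hilbert transform and of $M$. If it did, Corollary~\ref{cor:L2} would be a routine consequence of Theorem~\ref{thm:LSSU}. It does not, even if we assume both Muckenhoupt--Wheeden conditions.

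\begin{theorem}\label{thm:counter}
Given $p$, $1<p<\infty$, there is a pair of weights $(\sigma,u)$ such that \eqref{eq:MW} holds and the operators $H_\eps(\cdot\,\sigma):L^p(\sigma)\to L^p(u)$ are uniformly bounded, but $H_\sharp(\cdot\,\sigma):L^p(\sigma)\to L^p(u)$ is unbounded.
\end{theorem}

\begin{remark}
Our results are confined to the Hilbert transform, because the sign of the derivative of its kernel is used in \eqref{eq:monotone} below. We do not know whether, for $1<p<2$, it is enough to take $E=I$ in \eqref{eq:test-dual} and add an $A_p$ condition with tails.
\end{remark}

Our proofs draw on several known ideas. The level sets and the maximum principle come from \cite{S2,LSU1}, the passage to a doubling radius from \cite{NTV}, the monotonicity of the kernel from \cite{LSU2,LSSU}, and the treatment of large martingale jumps from Davis \cite{Da}. We also use sparse domination \cite{La2,Le2} and a splitting by densities like the one in \cite{LPR,HyLa,CRV}. The main new step is Theorem~\ref{thm:expansion}, which takes the place of the doubling hypothesis in \cite{LSU1} and of the functional energy inequality in \cite{LSSU}. Its proof rests on a dichotomy. A mean zero piece of $f$ either interacts mainly with a single level set of the maximal transform, and then monotonicity applies, or it interacts with many level sets, and then it is controlled by $M$.

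The paper is organized as follows. In Section~\ref{sec:prelim} we state three intermediate results: a weak-type inequality, the theorem on expansions just mentioned, and a self-improvement of \eqref{eq:test}. They are proved in Sections~\ref{sec:weak}, \ref{sec:expansion} and~\ref{sec:bounded}. In Section~\ref{sec:main} we prove Theorem~\ref{thm:main} and its corollaries. The weights of Theorem~\ref{thm:counter} are constructed in Section~\ref{sec:counter}.

\section{Preliminary Results}\label{sec:prelim}

Functions are real valued, and implicit constants depend only on $p$. The center of an interval $I$ is $c_I$, and $aI$ is its concentric dilate. We write $\|\cdot\|_s$ for the norm of $L^s(\sigma)$ and
\[
\av fI=\frac1{\sigma(I)}\int_If\,d\sigma,
\]
with the value $0$ if $\sigma(I)=0$. Put $\fK=\fT+\fT^*$.

Restricting both measures to a bounded interval does not increase $\fT$ or $\fT^*$. So in Sections~\ref{sec:prelim}--\ref{sec:main} we may and do assume that \emph{$\sigma$ and $u$ are finite and compactly supported}. The general case follows by monotone convergence.

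The smoothness of the kernel gives the standard estimate
\[
|H_\eps\nu(x)-H_\eps\nu(x')|\le C_aM\nu(x')\qquad\text{if }|x-x'|\le a\eps.
\]
For $\delta\ge0$ define
\[
U_\delta\nu(x)=M\nu(x)+\sup\{|H_\eps\nu(x')|:\eps>\delta,\ |x-x'|<\eps\},\qquad U=U_0.
\]
The sets $\{U_\delta\nu>\lambda\}$, $\lambda>0$, are open and bounded, and $U_\delta\nu$ increases to $U\nu$ as $\delta\to0$. By the estimate above,
\begin{gather}
U_\delta\nu\approx M\nu+\sup_{\eps>\delta}|H_\eps\nu|,\label{eq:U}\\
|H_\eps\nu(x)|\le C_aU_\delta\nu(x')\qquad\text{if $\eps>\delta$ and $|x-x'|\le a\eps$.}\label{eq:maxprinciple}
\end{gather}
In particular $H_\natural\nu\lesssim U\nu$.

We use the two dyadic grids
\[
\D^\pm=\{2^{-k}([0,1)+j\pm(-1)^k/3):j,k\in\mathbb Z\}.
\]
Every interval of length $2r$ is contained in a member of $\D^+\cup\D^-$ of length at most $12r$. Each grid $\D$ has a member $I_0$ containing $\supp\sigma\cup\supp u$; we fix one. Let $M^\D$ be the maximal operator formed with the averages $\av{|f|}I$, $I\in\D$. It is bounded on $L^s(\sigma)$ for $s>1$. The martingale difference of $f$ on $I\in\D$ is
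\[
\Delta_If=\sum_{I'\text{ child of }I}(\av f{I'}-\av fI)\chi_{I'}.
\]

Given $0\le G\in L^p(\sigma)$, its \emph{principal intervals} $\mathcal F$ are defined as usual. The first is $I_0$. The stopping children of $F\in\mathcal F$ are the maximal dyadic $I\subset F$ with $\av GI>2a_F$, where $a_F=\av GF$. Since the $a_F$ increase geometrically, $\sum_Fa_F\chi_F\le2M^\D G$. Hence
\begin{equation}\label{eq:principal}
\sum_Fa_F^p\,\sigma(F)\le\Big\|\sum_Fa_F\chi_F\Big\|_p^p\lesssim\|G\|_p^p.
\end{equation}

The last assertion of the following lemma is Sawyer's theorem \cite{S1}.

\begin{lemma}\label{lem:M}
Let $A=\sup_Iu(I)^{1/p}\sigma(I)^{1/p'}/|I|$. Then $A\lesssim\fT$, and
\[
\|M(f\sigma)\|_{L^p(u)}\lesssim\fT\|f\|_p.
\]
\end{lemma}

\begin{proof}
The atoms of $\sigma$ form a $u$-null set, so \eqref{eq:M-by-H} gives $\int_IM(\chi_I\sigma)^p\,du\lesssim\fT^p\sigma(I)$. This implies $A\lesssim\fT$. For the second claim it is enough to consider intervals $J\subset I_0$ in one of the two grids. If $F$ is the smallest principal interval of $|f|$ containing $J$, then $|J|^{-1}\int_J|f|\,d\sigma\le2a_FM(\chi_F\sigma)$ on $J$. Now apply the testing condition on each $F$ and use \eqref{eq:principal}.
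\end{proof}

Our first intermediate result is a weak-type inequality. It is a variant, with a linear testing condition, of the weak-type theorem in \cite{LSU1}.

\begin{theorem}\label{thm:weak}
For all $f\in L^p(\sigma)$, $\|U(f\sigma)\|_{L^{p,\infty}(u)}\lesssim\fK\|f\|_p$.
\end{theorem}

To state the second we need a construction. Suppose $h_I\in L^1(\sigma)$ vanishes off $I$ and $\int h_I\,d\sigma=0$. Choose a median $y_I\in\bar I$ of the measure $|h_I|\sigma$. Define
\[
\tilde h_I(y)=\operatorname{sgn}(y-y_I)\,|h_I(y)|,\qquad
d_I=\int_I|y-y_I|\,|h_I(y)|\,d\sigma(y),
\]
where the value of the sign at $y=y_I$ is chosen in $[-1,1]$ so that $\int\tilde h_I\,d\sigma=0$. This is possible because $y_I$ is a median. If $x\notin5I$, we may subtract $1/(x-y_I)$ from the kernel to get
\begin{equation}\label{eq:monotone}
\bigg|\int\frac{h_I(y)\,d\sigma(y)}{x-y}\bigg|
\le\int\frac{|y-y_I|\,|h_I(y)|}{(x-y)(x-y_I)}\,d\sigma(y)
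=\int\frac{\tilde h_I(y)\,d\sigma(y)}{x-y}
\approx\frac{d_I}{|x-c_I|^2}.
\end{equation}
For a family $\I$ of intervals we write $h_\I=\sum_{I\in\I}h_I$ and $\tilde h_\I=\sum_{I\in\I}\tilde h_I$.

\begin{defin}
Let $\Phi,\Psi\ge0$ be Borel functions and let $B\ge0$. An \emph{expansion} of $f$ over a grid $\D$, with data $(\Phi,\Psi,B)$, is a family $\{h_I\}_{I\in\D}$ of mean zero functions as above with the following three properties.
\begin{enumerate}
\item[(E1)] The series $\sum h_I$ and $\sum\tilde h_I$ converge unconditionally in $L^1(\sigma)$. For every $J\in\D$, the functions $|f|$, $|h_J|$ and $|\sum_{I\subseteq J}h_I|$ are at most $\Phi$, $\sigma$-almost everywhere.
\item[(E2)] Let $s_J=f-\sum_{I\subseteq J}h_I$. For $u$-almost every $x$,
\[
\bigg|\int_{\eps<|x-y|\le r}\frac{s_J(y)\,d\sigma(y)}{x-y}\bigg|\le\Psi(x)
\]
whenever $0<\eps<r$ and $[x-r,x+r]\subset J\in\D$.
\item[(E3)] There are numbers $b(\I)\geq0$, $\I\subset\D$, such that $\sum_jb(\I_j)\le B$ for pairwise disjoint families $\I_j$, and
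\[
\int_{\{M(\Phi\sigma)\le\lambda\}}\big(H_\sharp(h\sigma)-\theta\lambda\big)_+\,du\le\theta^{-p}\lambda^{1-p}\,b(\I)
\]
for $h\in\{h_\I,\tilde h_\I\}$ and all $\lambda>0$, $0<\theta\le1$.
\end{enumerate}
\end{defin}

These properties persist if we increase $\Phi$, $\Psi$ or $B$. So expansions over the two grids can always be given the same data, by adding.

\begin{theorem}\label{thm:expansion}
If $f$ has an expansion with data $(\Phi,\Psi,B)$ over each of $\D^+$ and $\D^-$, then
\begin{equation}\label{eq:expansion}
\int U(f\sigma)^p\,du\lesssim B+\int\big(\Psi+M(\Phi\sigma)\big)^p\,du.
\end{equation}
\end{theorem}

We will apply Theorem~\ref{thm:expansion} twice. The first application gives our third intermediate result, which does not require the dual testing condition.

\begin{theorem}\label{thm:bounded}
If $F$ is a bounded interval and $|\varphi|\le\chi_F$, then
\[
\int_FH_\sharp(\varphi\sigma)^p\,du\lesssim\fT^p\sigma(F).
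\]
\end{theorem}

\section{Proof of Theorem~\ref{thm:weak}}\label{sec:weak}

Let $\nu=f\sigma$. For $x\in\supp u$ write $B_r=[x-r,x+r]$ and put
\[
\mathcal Mf(x)=\sup_{r>0}\bigg(\frac1{u(B_r)}\int_{B_r}|f|^p\,d\sigma\bigg)^{1/p},\qquad
\kappa(r)=\frac{u(B_r)^{1/p}\sigma(B_r)^{1/p'}}r.
\]
By Lemma~\ref{lem:M}, $\kappa(r)\lesssim\fK$. Fix $\lambda>0$, and let $X$ be the union of $\{\fK\,\mathcal Mf>\lambda\}$ and the complement of $\supp u$. The Besicovitch covering lemma gives $u(X)\lesssim(\fK/\lambda)^p\|f\|_p^p$. If $x\notin X$, then by H\"older's inequality
\begin{equation}\label{eq:kappa}
\frac{|\nu|(B_r)}r\le\frac\lambda\fK\,\kappa(r),\qquad\text{and so}\qquad M\nu(x)\lesssim\lambda.
\end{equation}

Let $\Omega=\{U\nu>\lambda\}$, and let $W$ range over the maximal dyadic intervals with $9W\subset\Omega$. These Whitney intervals cover $\Omega$, their triples have bounded overlap, and $\dist(W,\Omega^c)\lesssim|W|$. Put $\nu_W=\chi_{3W}\nu$. Let $C_1\ge1$ be a large constant, and suppose that $x\in W\setminus X$ and $U\nu(x)>C_1\lambda$.

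For every $\eps>0$, with $\eps'=\max(\eps,|W|)$, inequalities \eqref{eq:maxprinciple} and \eqref{eq:kappa} give
\[
|H_\eps(\nu-\nu_W)(x)|\le|H_{\eps'}\nu(x)|+CM\nu(x)\lesssim\lambda.
\]
Hence, if $C_1$ is large, there is an $\eps$ with $|H_\eps\nu_W(x)|\gtrsim C_1\lambda$. Let $\rho=2^j\eps$, where $j\geq0$ is the least integer such that
\[
\rho\ge|W|/2\qquad\text{or}\qquad u(B_{2\rho})\le4^pu(B_\rho).
\]
For $0\le i<j$ we have $\kappa(2^i\eps)\le\frac12\kappa(2^{i+1}\eps)$. Therefore, by \eqref{eq:kappa},
\[
|H_\eps\nu_W(x)-H_{2\rho}\nu_W(x)|\lesssim\frac\lambda\fK\sum_{i=1}^{j+1}\kappa(2^i\eps)\lesssim\lambda,
\]
and so $|H_{2\rho}\nu_W(x)|\gtrsim C_1\lambda$. If $\rho\ge|W|/2$, the left side would be at most $CM\nu(x)\lesssim\lambda$. Thus, for large $C_1$, we have $B_{2\rho}\subset3W$ and $u(B_{2\rho})\le4^pu(B_\rho)$.

Let $0<\eta<\rho$. On $B_\rho$, the function $H_\eta(\chi_{\R\setminus B_{2\rho}}\nu_W)$ differs from the number $H_{2\rho}\nu_W(x)$ by at most $CM\nu(x)\lesssim\lambda$. For the remaining part of $\nu_W$ we use \eqref{eq:test-dual}:
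\begin{align*}
\bigg|\int_{B_\rho}H_\eta(\chi_{B_{2\rho}}\nu)\,du\bigg|
&=\bigg|\int_{B_{2\rho}}f\,H_\eta(\chi_{B_\rho}u)\,d\sigma\bigg|\\
&\le\fT^*\mathcal Mf(x)\,u(B_{2\rho})\le4^p\lambda\,u(B_\rho).
\end{align*}
We can therefore fix $C_1=C_1(p)$ so that
\[
\int_{B_\rho}|H_\eta\nu_W|\,du\ge\lambda\,u(B_\rho)\qquad\text{for all }0<\eta<\rho.
\]

Apply the Besicovitch lemma to the points $x$ as above whose radius $\rho$ exceeds a given $\eta$. Their outer $u$-measure is at most a constant times
\begin{align*}
\frac1\lambda\int_{3W}|H_\eta\nu_W|\,du
&\le\frac2\lambda\sup_{E\subset3W}\bigg|\int_{3W}f\,H_\eta(\chi_Eu)\,d\sigma\bigg|\\
&\le\frac{2\fT^*}\lambda\,u(3W)^{1/p'}\|f\chi_{3W}\|_p.
\end{align*}
Let $\eta\to0$, sum over $W$, and use H\"older's inequality. This yields
\[
\lambda^pu(U\nu>C_1\lambda)\lesssim\fK^p\|f\|_p^p+\fK\|f\|_p\big(\lambda^pu(U\nu>\lambda)\big)^{1/p'}.
\]
Since $u$ is finite, $S=\sup_{\lambda\le\lambda_0}\lambda^pu(U\nu>\lambda)$ is finite for every $\lambda_0$. The last inequality gives $S\lesssim\fK^p\|f\|_p^p+\fK\|f\|_pS^{1/p'}$. Hence $S\lesssim\fK^p\|f\|_p^p$, uniformly in $\lambda_0$. \qed

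\section{Proof of Theorem~\ref{thm:expansion}}\label{sec:expansion}

We begin with a lemma that uses only the bound $d_I\le|I|\int_I\Phi\,d\sigma$, which follows from (E1).

\begin{lemma}\label{lem:poisson}
Let $0\le g\in L^1(u)$ and $\lambda>0$. Suppose that every $I$ in the family $\I\subset\D$ satisfies
\[
\int_{\R\setminus I}\frac{g(x)\,du(x)}{|x-c_I|^2}\ge\lambda.
\]
Then
\[
\lambda\sum_{I\in\I}d_I\lesssim\int g\,M(\Phi\sigma)\,du.
\]
\end{lemma}

\begin{proof}
The integral in the hypothesis is at most $16\sum_{t\ge1}|2^tI|^{-2}\int_{2^tI}g\,du$. So for each $I\in\I$ there is an integer $t\ge1$ such that
\begin{equation}\label{eq:depth}
\int_{2^tI}g\,du\ge c\,2^{-t/2}\lambda\,|2^tI|^2.
\end{equation}
Fix $t$, and consider the intervals $I\in\I$ satisfying \eqref{eq:depth}. Their lengths are bounded. By the Vitali lemma we can select pairwise disjoint intervals $L_i$ from among the $2^tI$, so that each such $I$ satisfies $I\subset5L_i$ and $|I|\le2^{1-t}|L_i|$ for some $i$. For a fixed $i$, summing over the possible lengths of $I$ gives
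\[
\sum_Id_I\lesssim2^{-t}|L_i|\int_{5L_i}\Phi\,d\sigma\lesssim2^{-t}|L_i|^2\inf_{L_i}M(\Phi\sigma).
\]
Since $L_i$ satisfies \eqref{eq:depth}, it follows that
\[
\lambda\sum_Id_I\lesssim2^{-t/2}\int_{L_i}g\,M(\Phi\sigma)\,du.
\]
Now sum in $i$ and in $t$.
\end{proof}

Let $\nu=f\sigma$. We may assume that $\nu\neq0$ and that the right side of \eqref{eq:expansion} is finite. It suffices to estimate $U_\delta\nu$ uniformly in $\delta>0$. Note that $U_\delta\nu\le M(\Phi\sigma)+\|f\|_1/\delta$, so $U_\delta\nu$ is finite $u$-almost everywhere.

\medskip\noindent{\bf Step 1: level sets.}
Let $\Omega_k=\{U_\delta\nu>2^k\}$, and define the \emph{level} of an interval by
\[
\lev(I)=\max\{k\in\mathbb Z:5I\subset\Omega_k\}.
\]
This is an integer, because $U_\delta\nu$ is locally bounded below and is finite Lebesgue almost everywhere. If $I\subset J$, then $\lev(I)\ge\lev(J)$.

Let $m$ be a large integer, to be fixed in Step 2. For $x\in\Omega_k\setminus\Omega_{k+1}$ put $r(x)=\frac1{100}\dist(x,\Omega_{k-m}^c)$. In at least one of the two grids, the interval $[x-r(x),x+r(x)]$ is contained in a dyadic interval of level at least $k-m$. Fix a grid $\D$. Let $E_k$ be the set of $x\in\Omega_k\setminus\Omega_{k+1}$ for which this happens in $\D$, (E2) holds, and
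\[
\Psi(x)+M(\Phi\sigma)(x)\le2^{k-m}.
\]
For $x\in E_k$ let $J(x)$ be the maximal interval of $\D$ that contains $x$ and has level at least $k-m$. It contains $[x-r(x),x+r(x)]$.

At almost every point of $\Omega_k\setminus\Omega_{k+1}$ that belongs to $E_k$ for neither grid, we have $U_\delta\nu\le2^{m+1}(\Psi+M(\Phi\sigma))$. So it is enough to prove, uniformly in $n$, that the finite quantity
\[
\Sigma=\sum_{|k|\le n}2^{kp}u(E_k)
\]
is bounded by the right side of \eqref{eq:expansion}. We redefine $E_k$ to be empty for $|k|>n$, and put
\[
g=\sum_k2^{k(p-1)}\chi_{E_k},\qquad\text{so that}\quad\int g^{p'}\,du=\Sigma.
\]
By (E3) with $\lambda=2^k$, for $h\in\{h_\I,\tilde h_\I\}$ and $0<\theta\le1$,
\begin{equation}\label{eq:block}
2^{k(p-1)}\int_{E_k}H_\sharp(h\sigma)\,du\le\theta\,2^{kp}u(E_k)+\theta^{-p}b(\I).
\end{equation}

\medskip\noindent{\bf Step 2: a pointwise estimate.}
Fix $x\in E_k$, and write $r=r(x)$ and $J=J(x)$. The constants in the next three displays do not depend on $m$. By \eqref{eq:U}, if $m$ is large there is an $\eps>\delta$ with $|H_\eps\nu(x)|\ge c2^k$. By \eqref{eq:maxprinciple}, $|H_t\nu(x)|\le C2^{k-m}$ whenever $t\ge r$ and $t>\delta$. Thus $\eps<r$ if $m$ is large. The annulus $\mathcal R=\{y:\eps<|x-y|\le r\}$ is contained in $J$, and
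\begin{equation}\label{eq:large}
\bigg|\int_{\mathcal R}\frac{f(y)\,d\sigma(y)}{x-y}\bigg|\ge c2^k-C2^{k-m}.
\end{equation}

Let $h^{(l)}=\sum_{\lev(I)=l}h_I$. A dyadic interval that meets $J$ is contained in $J$ exactly when its level is at least $k-m$. Therefore, on $J$,
\[
f=s_J+\sum_{l=k-m}^kh^{(l)}+\sum_{\substack{I\subseteq J\\ \lev(I)>k}}h_I.
\]
Insert this in \eqref{eq:large}. The first term contributes at most $\Psi(x)$, and $h^{(l)}$ contributes at most $2H_\sharp(h^{(l)}\sigma)(x)$.

Group the last sum according to the maximal intervals $R\subseteq J$ of level greater than $k$. Since $x\notin\Omega_{k+1}$, we have $x\notin5R$. At most four of the $R$ meet both $\mathcal R$ and its complement. By (E1), each of these contributes at most
\[
\frac1{\dist(x,R)}\int_R\Phi\,d\sigma\le CM(\Phi\sigma)(x).
\]
If $R\subset\mathcal R$, we apply \eqref{eq:monotone} to each $I\subseteq R$. Since $\Psi(x)+M(\Phi\sigma)(x)\le2^{k-m}$, we can now fix $m$, an absolute constant, so that
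\begin{equation}\label{eq:pointwise}
2^k\lesssim\sum_{l=k-m}^kH_\sharp(h^{(l)}\sigma)(x)+\sum_{\substack{I\subseteq J(x)\\ \lev(I)>k}}\frac{d_I}{|x-c_I|^2},\qquad x\in E_k.
\end{equation}

For $I\in\D$ define
\[
z_k(I)=2^{k(p-1)}\int_{\{x\in E_k:\,I\subseteq J(x)\}}\frac{du(x)}{|x-c_I|^2}\qquad\text{if }k<\lev(I),
\]
and $z_k(I)=0$ otherwise. Let $Z_I=\sum_kz_k(I)$, which is finite. Multiply \eqref{eq:pointwise} by $2^{k(p-1)}$, integrate over $E_k$, and sum in $k$. The families $\{I:\lev(I)=l\}$ are disjoint, and each occurs for $m+1$ values of $k$. So \eqref{eq:block} gives
\begin{equation}\label{eq:reduced}
\Sigma\lesssim\theta\Sigma+\theta^{-p}B+\sum_Id_IZ_I.
\end{equation}
We split the intervals with $Z_I>0$ into two classes. Let $\tau=1/(4m+4)$.

\medskip\noindent{\bf Step 3: intervals with a dominant level.}
Let $\I_k$ consist of those $I$ for which $k$ is the least index with $z_k(I)\ge\tau Z_I$. These families are disjoint. If $I\in\I_k$, then $\lev(I)>k$, so $5I$ does not meet $E_k$. Take any finite subfamily $\I\subset\I_k$. For $x\in E_k$, the terms in \eqref{eq:monotone} are all positive, and so
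\[
\sum_{I\in\I}\frac{d_I}{|x-c_I|^2}\lesssim\int\frac{\tilde h_\I(y)\,d\sigma(y)}{x-y}\le H_\sharp(\tilde h_\I\sigma)(x).
\]
By \eqref{eq:block},
\[
\sum_{I\in\I}d_IZ_I\le\frac1\tau\sum_{I\in\I}d_Iz_k(I)\lesssim\theta\,2^{kp}u(E_k)+\theta^{-p}b(\I).
\]
Summing in $k$, and then taking the supremum over the finite subfamilies, we get
\begin{equation}\label{eq:dominant}
\sum_k\sum_{I\in\I_k}d_IZ_I\lesssim\theta\Sigma+\theta^{-p}B.
\end{equation}

\medskip\noindent{\bf Step 4: the remaining intervals.}
Let $\I_*$ be the family of those $I$ with $z_k(I)<\tau Z_I$ for every $k$. For any dyadic $I$ put $Y_l(I)=\sum_{k<l}z_k(I)$, and define a function on $\bigcup_lE_l$ by
\[
Y(x)=Y_{l-m}(J(x)),\qquad x\in E_l.
\]
We claim that
\begin{equation}\label{eq:frozen}
\tfrac12Y(x)\le Y_{l-m}(I)\le2Y(x)\qquad\text{if $x\in E_l$ and $I\subseteq J(x)$.}
\end{equation}
Let $k<l-m$, so that $k<\lev(J(x))\le\lev(I)$, and let $x'\in E_k$. Since $5J(x)\subset\Omega_{l-m}\subset\Omega_{k+1}$, we have $x'\notin5J(x)$. In particular $J(x')$ is not contained in $J(x)$. Hence $I\subseteq J(x')$ if and only if $J(x)\subseteq J(x')$. Moreover, the ratio $|x'-c_I|/|x'-c_{J(x)}|$ lies between $4/5$ and $6/5$. Thus $z_k(I)$ and $z_k(J(x))$ agree up to a factor of $2$, which proves \eqref{eq:frozen}.

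Now let $I\in\I_*$, with $2^j\le Z_I<2^{j+1}$. Let $l_0$ be the least integer with $Y_{l_0}(I)\ge Z_I/4$. Since every $z_k(I)$ is less than $\tau Z_I$,
\[
Y_{l_0+m}(I)\le\tfrac14Z_I+(m+1)\tau Z_I=\tfrac12Z_I.
\]
So the indices $l\ge l_0+m$ account for at least half of $Z_I$. For these indices $Z_I/4\le Y_{l-m}(I)\le Z_I$. By \eqref{eq:frozen}, every $x\in E_l$ that occurs in the integral defining $z_l(I)$ then belongs to
\[
G_j=\{x:2^{j-3}\le Y(x)<2^{j+2}\},
\]
and it lies outside $5I$. Consequently
\[
\int_{\R\setminus I}\frac{g(x)\chi_{G_j}(x)\,du(x)}{|x-c_I|^2}\ge\frac{Z_I}2\ge2^{j-1}.
\]
Apply Lemma~\ref{lem:poisson} to $g\chi_{G_j}$, for each $j$. The sets $G_j$ have bounded overlap, so
\begin{equation}\label{eq:spread}
\sum_{I\in\I_*}d_IZ_I\lesssim\sum_j\int_{G_j}g\,M(\Phi\sigma)\,du\lesssim\Sigma^{1/p'}\|M(\Phi\sigma)\|_{L^p(u)}.
\end{equation}

Combine \eqref{eq:reduced}, \eqref{eq:dominant} and \eqref{eq:spread}, and take $\theta$ small. Since $\Sigma$ is finite, we conclude that $\Sigma\lesssim B+\|M(\Phi\sigma)\|_{L^p(u)}^p$. \qed

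\section{Proof of Theorem~\ref{thm:bounded}}\label{sec:bounded}

We will verify (E3) for the martingale expansion of $\varphi$ using only the constant $A$ of Lemma~\ref{lem:M}. This is where the unweighted theory enters. Because $u$ may be singular, we need a sparse bound that holds at every point, so we include its proof; the argument is that of \cite{La2,Le2}.

\begin{lemma}\label{lem:sparse}
Let $\mu$ be a finite signed measure supported in a half-open interval $Q_0$, and put $\alpha(Q)=|\mu|(3Q)/|Q|$. There is a family $\mathcal S$ of dyadic subintervals of $Q_0$ such that, for each $S\in\mathcal S$, the members of $\mathcal S$ strictly inside $S$ cover at most half of $S$, and
\[
H_\sharp\mu(x)\lesssim\sum_{S\in\mathcal S}\alpha(S)\chi_S(x)\qquad\text{for every }x\in Q_0.
\]
\end{lemma}

\begin{proof}
Put $Q_0$ in $\mathcal S$. The stopping children of $S\in\mathcal S$ are the maximal dyadic $P\subsetneq S$ such that
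\[
\bigg|\int_{3S\setminus3P}\frac{d\mu(y)}{c_P-y}\bigg|+\alpha(P)>C_0\,\alpha(S).
\]
At every point of $P$ the left side is at most $CU(\chi_{3S}\mu)$. By \eqref{eq:U} and the classical weak $(1,1)$ inequalities for $H_\sharp$ and $M$ on measures, the stopping children cover at most half of $S$ if $C_0$ is large.

Suppose that $x\in P\subseteq S$ and that $P$ is not contained in a stopping child of $S$. Replacing $c_P$ by $x$ in the integral changes it by at most
\[
C\sum_{P\subsetneq Q\subseteq S}\frac{|P|}{|Q|}\,\alpha(Q)\lesssim\alpha(S).
\]
Hence $|\int_{3S\setminus3P}d\mu(y)/(x-y)|+\alpha(P)\lesssim\alpha(S)$. The same bound follows when $P$ is itself a stopping child, by comparison with its dyadic parent. Adding these bounds along the chain of stopping intervals above an arbitrary dyadic $P\ni x$, we get
\[
\bigg|\int_{\R\setminus3P}\frac{d\mu(y)}{x-y}\bigg|+\alpha(P)\lesssim\sum_{S\in\mathcal S}\alpha(S)\chi_S(x).
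\]
If $\eps\le|P|<2\eps$, the left side dominates $\frac12|H_\eps\mu(x)|$. If $\eps>|Q_0|$, then $H_\eps\mu(x)=0$.
\end{proof}

\begin{lemma}\label{lem:Ap}
Let $s=p+1$. For all $h\in L^s(\sigma)$ and $t>0$,
\[
t^p\,u\big(H_\sharp(h\sigma)>t,\ M\sigma\le t\big)\lesssim A^p\|h\|_s^s.
\]
\end{lemma}

\begin{proof}
Replacing $\sigma$ by $\sigma/t$, we may assume that $t=1$. Apply Lemma~\ref{lem:sparse} to $\mu=h\sigma$, with $Q_0$ containing the supports of $\sigma$ and $u$. Only those $S$ with $\alpha(S)>0$ that meet $\{M\sigma\le1\}$ matter. Each of them belongs to exactly one of the families $\mathcal S_{ij}$, $i\in\mathbb Z$, $j\ge0$, defined by
\[
2^{i-1}<\av{|h|}{3S}\le2^i,\qquad2^{-j-1}<\frac{\sigma(3S)}{|3S|}\le2^{-j}.
\]
Let $N_{ij}=\sum_{S\in\mathcal S_{ij}}\chi_S$. On $Q_0\cap\{M\sigma\le1\}$ we have $H_\sharp(h\sigma)\lesssim\sum_{i,j}2^{i-j}N_{ij}$. So at every point of $Q_0$ in the set to be estimated there are $i,j$ with
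\[
N_{ij}>t_{ij}:=c\,2^{j-i-\eta(|i|+j)},\qquad\eta=\frac1{4s}.
\]

Every $S\in\mathcal S_{ij}$ is contained in $\{M(|h|^s\sigma)\ge c2^{is-j}\}$, a set of Lebesgue measure at most $C2^{j-is}\|h\|_s^s$. The set $\{N_{ij}>t_{ij}\}$ is a disjoint union of members of $\mathcal S_{ij}$. By sparseness, their total length is at most $C2^{-t_{ij}}2^{j-is}\|h\|_s^s$. For each of them the definition of $A$ gives
\[
u(S)\le A^p|3S|^p\sigma(3S)^{1-p}\lesssim A^p2^{j(p-1)}|S|.
\]
Therefore
\[
u(N_{ij}>t_{ij})\lesssim A^p\|h\|_s^s\,2^{jp-is}\,2^{-t_{ij}}.
\]
It remains to sum in $i$ and $j$. If $i<0$, then $t_{ij}=c2^{(1-\eta)(|i|+j)}$, and convergence is clear. If $i\ge0$, we use $2^{-t_{ij}}\lesssim t_{ij}^{-(p+1/2)}$ to get $2^{jp-is}2^{-t_{ij}}\lesssim2^{-(i+j)/4}$.
\end{proof}

We now prove Theorem~\ref{thm:bounded}. Restrict both measures to $F$; we may assume that the restrictions are non-zero. In either grid, let $h_I=\Delta_I\varphi$ for $I\subseteq I_0$, and $h_I=0$ otherwise. The measure $|h_I|\sigma$ gives equal mass to the two children of $I$. So we may take $y_I=c_I$, and then $\tilde h_I=\pm h_I$.

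Property (E1) holds with $\Phi=2$. On $J$ we have $s_J=\av\varphi J$, $\sigma$-almost everywhere, so (E2) holds with $\Psi=2H_\sharp\sigma$.

To check (E3), let $h\in\{h_\I,\tilde h_\I\}$ and $t\ge\theta\lambda$. Apply Lemma~\ref{lem:Ap} to $h/\theta$ at height $t/\theta\geq\lambda$:
\[
u\big(H_\sharp(h\sigma)>t,\ M(\Phi\sigma)\le\lambda\big)\lesssim A^p\,\theta^{-1}t^{-p}\|h\|_s^s.
\]
Integrating in $t$ over $(\theta\lambda,\infty)$ gives the bound $CA^p\theta^{-p}\lambda^{1-p}\|h\|_s^s$. By Burkholder's square function inequality \cite{Bu}, the estimate in (E3) holds with
\[
b(\I)=CA^p\int\Big(\sum_{I\in\I}|h_I|^2\Big)^{s/2}d\sigma.
\]
Since $s>2$, disjoint families satisfy
\[
\sum_jb(\I_j)\le b(\D)\lesssim A^p\|\varphi\|_s^s\lesssim\fT^p\sigma(F).
\]
Finally, $\int(\Psi+M(\Phi\sigma))^p\,du\lesssim\fT^p\sigma(F)$ by \eqref{eq:test} and Lemma~\ref{lem:M}. Theorem~\ref{thm:expansion} now gives the result. \qed

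\section{Proof of Theorem~\ref{thm:main} and Corollaries~\ref{cor:L2} and~\ref{cor:two-sided}}\label{sec:main}

It is clear that $\fT\le\fN$. Since $|H_\eps\nu|\le H_\natural\nu$, and the adjoint of $H_\eps(\cdot\,\sigma)$ is $-H_\eps(\cdot\,u)$, we also have $\fT^*\le\fN$.

For the converse, fix $f\in L^p(\sigma)$ and a grid $\D$. We construct an absolutely convergent expansion of $f$. The first step is the decomposition of Davis \cite{Da}. For dyadic $I\subseteq I_0$ let
\[
m_I=\max\{\av{|f|}Q:I\subseteq Q\subseteq I_0,\ Q\in\D\}.
\]
Call a child $I'$ of $I$ a \emph{jump} if $\av{|f|}{I'}>2m_I$. In this case $\sigma(I')<\sigma(I)/2$, so at most one child of $I$ is a jump. If there is one, put
\[
\beta_I=\Delta_If,\qquad\gamma_I=\av{|f|}{I'}\chi_{I'}.
\]
Otherwise put $\beta_I=\gamma_I=0$. Since $\beta_I$ has mean zero,
\[
|\beta_I|\le2\gamma_I+4\av{\gamma_I}I\chi_I.
\]
The averages of $|f|$ increase geometrically along a chain of jumps, so $\sum_I\gamma_I\le2M^\D f$. For $\psi\ge0$ we have
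\[
\int\psi\sum_I\av{\gamma_I}I\chi_I\,d\sigma\le\int M^\D\psi\,\sum_I\gamma_I\,d\sigma.
\]
By duality, the function $G=|f|+\sum_I|\beta_I|$ therefore satisfies $\|G\|_p\lesssim\|f\|_p$. Put $g=f-\sum_I\beta_I$. Then $|g|\le G$, and $|\Delta_Ig|=|\Delta_If-\beta_I|\le3m_I$.

Let $\mathcal F$ be the principal intervals of $G$, with averages $a_F$. For dyadic $I\subseteq I_0$ let $\pi(I)$ be the smallest member of $\mathcal F$ containing $I$. Define
\[
\alpha_F=\sum_{\pi(I)=F}\Delta_Ig,\qquad F\in\mathcal F.
\]
This function has mean zero and vanishes off $F$. It equals $\av g{F'}-\av gF$ on each stopping child $F'$ of $F$, and it equals $g-\av gF$ on the rest of $F$. If $\pi(I)=F$, then $m_I\le2a_F$ and $|\av gI|\le2a_F$. Applying this to the dyadic parent of $F'$ gives $|\av g{F'}|\le2a_F+6a_F$. Off the stopping children, $|g|\le2a_F$ almost everywhere. Thus
\begin{equation}\label{eq:alpha}
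|\alpha_F|\le9a_F\chi_F.
\end{equation}

Let $h_I=\beta_I+\alpha_I$ for $I\subseteq I_0$, where $\alpha_I=0$ if $I\notin\mathcal F$, and let $h_I=0$ for all other $I$. Then $f=\av f{I_0}+\sum_Ih_I$, $\sigma$-almost everywhere. We check the three properties of an expansion.

Let $\Phi=|f|+\sum_I|h_I|$. By \eqref{eq:alpha} and \eqref{eq:principal}, $\|\Phi\|_p\lesssim\|f\|_p$. Since $|\tilde h_I|\le|h_I|$, property (E1) holds.

Next let $J\subseteq I_0$ and $F=\pi(J)$. On $J$ we have $s_J=\av f{I_0}+\sum_{I\supsetneq J}h_I$. Every $\beta_I$ with $I\supsetneq J$, and every $\alpha_I$ with $I\supsetneq F$, is constant on $J$. So on $J$ the function $s_J$ is either a constant or $\alpha_F$ plus a constant. Since $\av{s_J}J=\av fJ$, the constant is at most $11a_F$ in absolute value. If $J\supsetneq I_0$, then $s_J=\av f{I_0}\chi_{I_0}$, $\sigma$-almost everywhere. Intervals disjoint from $I_0$ are $u$-null. Hence (E2) holds with
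\[
\Psi^p=\sum_{F\in\mathcal F}\chi_F\big(2H_\sharp(\alpha_F\sigma)+22a_FH_\sharp(\chi_F\sigma)\big)^p.
\]
By \eqref{eq:alpha}, Theorem~\ref{thm:bounded} and \eqref{eq:principal},
\[
\int\Psi^p\,du\lesssim\fT^p\sum_Fa_F^p\,\sigma(F)\lesssim\fT^p\|f\|_p^p.
\]

Finally, Theorem~\ref{thm:weak} gives
\[
\int\big(H_\sharp(h\sigma)-\theta\lambda\big)_+\,du\lesssim\fK^p(\theta\lambda)^{1-p}\|h\|_p^p.
\]
So (E3) holds with
\[
b(\I)=C\fK^p\Big\|\sum_{I\in\I}|h_I|\Big\|_p^p,\qquad B=C\fK^p\|\Phi\|_p^p.
\]
Carry out this construction in both grids. Theorem~\ref{thm:expansion} and Lemma~\ref{lem:M} then yield
\[
\|H_\natural(f\sigma)\|_{L^p(u)}\lesssim\|U(f\sigma)\|_{L^p(u)}\lesssim\fK\|f\|_p.
\]
This proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:L2}]
The conditions are necessary by Theorem~\ref{thm:LSSU} and the inequality $\fT\le\fN$. Conversely, they imply the hypotheses of Theorem~\ref{thm:LSSU}. So the $H_\eps(\cdot\,\sigma)$ are uniformly bounded, and $\fT^*<\infty$ by duality. Now apply Theorem~\ref{thm:main}.
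\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two-sided}]
Necessity is clear. For sufficiency, apply Theorem~\ref{thm:bounded} to $\varphi=\chi_E$, with $(u,\sigma,p')$ in place of $(\sigma,u,p)$. It shows that the second testing condition implies \eqref{eq:test-dual}. So Theorem~\ref{thm:main} gives the first norm inequality, and the second follows by symmetry.
\end{proof}

\section{A counterexample to the two-weight Cotlar inequality}\label{sec:counter}

We prove Theorem~\ref{thm:counter}. As in \cite{LSU2,RS}, one weight is of Cantor type and the other lives in its gaps. Here we make the gaps lopsided, so that the Hilbert transform is small in them only through the cancellation of two large terms.

For each large integer $L$ we construct weights supported in $[0,1]$, with total masses at most $2$. For these weights the two norms in \eqref{eq:MW} and $\sup_\eps\|H_\eps(\cdot\,\sigma)\|$ will be bounded independently of $L$, while $\|H_\sharp(\cdot\,\sigma)\|\gtrsim\log L$.

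This suffices. Indeed, take such pairs for a sequence $L_i\to\infty$, translate the $i$-th pair to $[4^i,4^i+1]$, and add them. The kernel $1/|x-y|$ is $O(4^{-\max(i,j)})$ between the $i$-th and $j$-th supports when $i\ne j$. So the interactions between different pairs have summable norms.

\medskip\noindent{\bf The weights.}
Let $n=L^3$ and $\rho=n^{-3}$. The set $\Gamma=[0,1/L)\cup[2/L,1)$ is a union of $N=n-L^2$ cells of length $1/n$. The \emph{children} of $[0,1)$ are the $N$ intervals of length $\rho$ concentric with these cells. Put
\[
X_{[0,1)}=[L^{-1}+L^{-2},\,L^{-1}+2L^{-2}].
\]
For any interval $I$, define its children and the set $X_I$ by translation and dilation. Distinct children of $I$ are at least $|I|/(2n)$ apart, and $X_I$ is at distance at least $L^{-2}|I|$ from all of them.

Start from $[0,1)$ and form $K$ generations of descendants, where $K$ will be chosen large depending on $L$. Let $\sigma$ be normalized Lebesgue measure on the union of generation $K$. Let $\mathcal T$ be the set of intervals of generations $0,\dots,K-1$. If $I$ has generation $j$, then
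\[
D_I:=\frac{\sigma(I)}{|I|}=\Lambda^j,\qquad\text{where }\Lambda=\frac1{N\rho}\ge n^2.
\]
Define
\[
u=\frac1K\sum_{I\in\mathcal T}\frac{\sigma(I)}{D_I^p}\,\frac{\chi_{X_I}}{|X_I|}.
\]
The supports of $\sigma$ and $u$ are disjoint. We write $H$ for the untruncated transform on $\supp u$.

\medskip\noindent{\bf Estimates on $X_I$.}
Let $x\in X_I$. We claim that
\begin{equation}\label{eq:local}
\begin{gathered}
|H(\chi_I\sigma)(x)|+M(\chi_I\sigma)(x)\lesssim D_I,\\
|H_{2|I|/L}(\chi_I\sigma)(x)|\ge D_I(\log L-C).
\end{gathered}
\end{equation}
By scaling we may take $I=[0,1)$ and $x=L^{-1}+t$, where $L^{-2}\le t\le2L^{-2}$. The measures $\sigma$ and $\frac nN\chi_\Gamma\,dy$ give the same mass $1/N$ to each cell. On the two components of $\Gamma$, the kernel and its truncation have total variation $O(L^2)$. So exchanging these measures changes the transforms by $O(L^2/N)=O(1)$. Now
\[
\int_\Gamma\frac{dy}{x-y}=\log\frac{L^{-1}+t}t-\log\frac{1-L^{-1}-t}{L^{-1}-t}=O(1),
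\]
because both logarithms equal $\log L+O(1)$. Truncation at $2/L$ removes the left component of $\Gamma$ and leaves $-\log L+O(1)$. An interval that contains $x$ and meets $\supp\sigma$ has length $\ell\ge1/n$, so it meets at most $3n\ell$ cells. This gives the bound for $M$ and proves \eqref{eq:local}.

For $f\in L^p(\sigma)$ let $f_I^*=\max\{\av{|f|}Q:I\subseteq Q\in\mathcal T\}$. The separation of the children gives
\begin{equation}\label{eq:outer}
\int_{\R\setminus I}\frac{|f(y)|\,d\sigma(y)}{|x-y|}\le2n\sum_{I\subsetneq Q\in\mathcal T}D_Q\av{|f|}Q\le D_If_I^*.
\end{equation}
By \eqref{eq:local} and \eqref{eq:outer}, $H_\sharp\sigma\gtrsim D_I\log L$ on $X_I$. Since $\sum_{I\in\mathcal T}\sigma(I)=K$, it follows that
\[
\|H_\sharp\sigma\|_{L^p(u)}\gtrsim\log L,\qquad\text{whereas}\quad\|1\|_p=1.
\]

\medskip\noindent{\bf Upper bounds for $H_\eps(\cdot\,\sigma)$ and $M(\cdot\,\sigma)$.}
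We may assume that $f\ge0$. In this section $\Delta_If$ denotes the martingale difference formed with the $N$ children $I'$ of $I$. Let $\delta_I=\av{|\Delta_If|}I$. We have
\[
f\chi_I=\av fI\chi_I+\Delta_If+\sum_{I'}(f-\av f{I'})\chi_{I'}.
\]
Let $x\in X_I$. The first term contributes $O(D_If_I^*)$ to $H(f\sigma)(x)$, by \eqref{eq:local}. The second contributes at most $L^2D_I\delta_I$. The summands in the third have mean zero, so together they contribute at most $2\rho L^4D_If_I^*\le D_If_I^*$.

If an interval contains $x$, then its triple contains every child of $I$ that it meets. Therefore
\[
M(f\chi_I\sigma)(x)\le3M\big((\av fI\chi_I+\Delta_If)\sigma\big)(x).
\]
Together with \eqref{eq:outer}, these estimates give
\begin{equation}\label{eq:upper}
|H(f\sigma)(x)|+M(f\sigma)(x)\lesssim D_I(f_I^*+L^2\delta_I),\qquad x\in X_I.
\end{equation}
By the inequalities of Doob and Burkholder, and H\"older's inequality when $p<2$,
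\[
\sum_{I\text{ in one generation}}\sigma(I)(f_I^*)^p\lesssim\|f\|_p^p,\qquad
\sum_{I\in\mathcal T}\sigma(I)\delta_I^p\lesssim K^{\max(0,1-p/2)}\|f\|_p^p.
\]

Now fix $\eps>0$. If $\eps<L^{-2}|I|$, then $H_\eps(f\sigma)=H(f\sigma)$ on $X_I$. If $\eps\ge|I|$, then $|H_\eps(f\sigma)|\le D_If_I^*$ on $X_I$, by \eqref{eq:outer}. The remaining case occurs for at most one generation, and there $|H_\eps(f\sigma)|\lesssim L^2D_If_I^*$. Altogether,
\[
\int\big(|H_\eps(f\sigma)|+M(f\sigma)\big)^p\,du\lesssim\big(1+L^{2p}K^{-\min(1,p/2)}\big)\|f\|_p^p.
\]

\medskip\noindent{\bf The upper bound for $M(\cdot\,u)$.}
Let $y\in\supp\sigma$ and $I\in\mathcal T$. If $Q$ is the smallest member of $\mathcal T$ containing both $y$ and $I$, then $\dist(y,X_I)\ge|Q|/(2n)$. Hence
\[
M(gu)(y)\le2n\max_{y\in Q\in\mathcal T}\frac1{|Q|}\int_Q|g|\,du.
\]
Summing a geometric series gives $u(Q)\le2u(X_Q)$, and so
\[
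\sigma(Q)\bigg(\frac{u(Q)}{|Q|}\bigg)^{p'}\le\Big(\frac2K\Big)^{p'-1}u(Q)\lesssim K^{1-p'}u(X_Q).
\]
The sets $X_Q\subset Q$ are disjoint. By Doob's inequality with respect to $u$,
\begin{align*}
\int M(gu)^{p'}\,d\sigma
&\lesssim n^{p'}K^{1-p'}\sum_{Q\in\mathcal T}u(X_Q)\bigg(\frac1{u(Q)}\int_Q|g|\,du\bigg)^{p'}\\
&\lesssim n^{p'}K^{1-p'}\int|g|^{p'}\,du.
\end{align*}
If $K$ is large enough in terms of $L$ and $p$, all of these upper bounds are independent of $L$. This proves Theorem~\ref{thm:counter}. \qed

\begin{remark}
For the weights of Theorem~\ref{thm:counter}, the constants $A$ and $\fT^*$ are finite. The proof in Section~\ref{sec:weak} uses only these two constants, so $H_\natural$ does satisfy the weak-type inequality. By Theorem~\ref{thm:main}, what fails is precisely \eqref{eq:test}. In particular, that condition cannot be replaced by separate testing conditions for the linear Hilbert transform and for $M$.
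\end{remark}

\end{document}
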